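# The equality $\mathfrak a_e=\mathfrak a_p=\mathfrak a_g$ and the complexity of maximal cofinitary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that maximal eventually different families of functions, maximal eventually different families of permutations, and maximal cofinitary groups have the same possible cardinalities. In particular $\mathfrak a_e=\mathfrak a_p=\mathfrak a_g$, and this cardinal is $\aleph_1$ exactly when $\mathrm{non}(\mathcal M)=\aleph_1$. The proof adapts the functional projection method of Fischer, Khomskii, Li and Millhouse. It also turns any $\mathbf\Sigma^1_2$ maximal cofinitary group into a $\mathbf\Pi^1_1$ one of the same size. Finally, we show that no maximal cofinitary group is closed.

## 1. Introduction

We identify functions with their graphs. Two functions are *eventually different* (e.d.) if their intersection is finite. An *MED family* is a maximal e.d. subset of $\omega^\omega$. An *MEP family* is a maximal e.d. subset of the group $S_\infty$ of permutations of $\omega$.

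A subgroup of $S_\infty$ is *cofinitary* if each non-identity element has finitely many fixed points, or equivalently, if it is an e.d. family. An *MCG* is a maximal cofinitary group. Thus a group that is an MEP family is an MCG. The least sizes of MED families, MEP families and MCGs are denoted $\mathfrak a_e$, $\mathfrak a_p$ and $\mathfrak a_g$.

### Previous results

**Size.** All three cardinals are at least $\mathrm{non}(\mathcal M)$, the least size of a nonmeager set (Bartoszyński [2]; Brendle, Spinas and Zhang [3]). They can have countable cofinality, and so can exceed $\mathrm{non}(\mathcal M)$ (Fischer and Törnquist [8]). Witnesses of size $\aleph_1$ have been obtained from parametrized diamonds [14] and from preservation theorems [7]. Whether any two of the three cardinals can be separated is a long-standing question; see [11], [7] and [5, Question 48].

**Complexity reduction.** Fischer, Schembecker and Schrittesser [5, §7] ask whether a $\Sigma^1_2$ MCG yields a $\Pi^1_1$ MCG of the same size. Millhouse and Schembecker [17] obtained a coanalytic *generating set*, assuming that the given group has a $\Sigma^1_2$ set of free generators and is also an MEP family.

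**Closed groups.** Kastermans showed that an MCG is not $K_\sigma$ [12] and has finitely many orbits [13]. Horowitz and Shelah constructed a Borel MCG [10], and Mejak and Schrittesser an $F_\sigma$ one [16]. Whether an MCG can be closed is asked in [6, 20]. This was known to be impossible for free groups and free products [16].

### New results

**Theorem A.** For a cardinal $\kappa$, the following are equivalent.

1. There is an MED family of size $\kappa$.
2. There is an MEP family of size $\kappa$.
3. There is an MCG of size $\kappa$.
4. There is a free group of size $\kappa$ that is an MEP family.
5. $\kappa\ge\mathrm{non}(\mathcal M)$, and there is $A\subseteq2^\omega$ of size $\kappa$ whose complement is a union of at most $\kappa$ many $G_\delta$ sets.

In particular, $\mathfrak a_e=\mathfrak a_p=\mathfrak a_g$.

**Corollary.**

1. If $\mathrm{non}(\mathcal M)=\aleph_1$, then $\mathfrak a_g=\aleph_1$. Hence $\mathfrak a_g=\mathrm{non}(\mathcal M)$ whenever $2^{\aleph_0}\le\aleph_2$.
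2. $\mathfrak a_g\le\mathfrak i$, the least size of a maximal independent family.

Part 1 is a counterpart of Pelayo-Gómez's recent solution of Roitman's problem, that $\mathfrak d=\aleph_1$ implies $\mathfrak a=\aleph_1$ [18]. We do not use that result.

Following [4], *$\mathbf\Pi^1_n$-Functional Projection* is the statement that every $\mathbf\Sigma^1_{n+1}$ set is the domain of a function into $\omega^\omega$ with $\mathbf\Pi^1_n$ graph. For $n=1$ it holds in ZFC, by Kondô's uniformization theorem. It holds for all $n\geq1$ in $L$ (Kanovei and Lyubetsky) and in $L[U]$; see [4].

**Theorem B.** Let $n\ge1$ and assume $\mathbf\Pi^1_n$-Functional Projection. If there is a $\mathbf\Sigma^1_{n+1}$ MED family, MEP family or MCG of size $\kappa$, then there are $\mathbf\Pi^1_n$ families of all three kinds of size $\kappa$. In particular, ZFC proves that a $\mathbf\Sigma^1_2$ MCG yields a $\mathbf\Pi^1_1$ MCG of the same size.

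**Theorem C.** Every MCG is oligomorphic, that is, it has finitely many orbits on $\omega^k$ for every $k$. No MCG is closed, or even $G_\delta$. Hence the $F_\sigma$ example of [16] has optimal Borel complexity.

### Method

Fischer, Khomskii, Li and Millhouse [4] observed that reductions in the style of Törnquist [21] need only two ingredients. One is a *function* assigning a witness to each member of a maximal family; it need not uniformize any given relation. The other is a Borel injection that writes members and their witnesses into a new family.

We apply this idea with completely arbitrary witness functions, and let the injection land in a family of a different kind. This turns a method for reducing complexity into one for comparing cardinals.

We also use ideas from elsewhere. Overwriting a family of codes on almost disjoint sets, and surgery on an action built from finite groups, are due to Horowitz and Shelah [10]; see also [16, 20]. Raghavan [19] used guessing by a family of size $\mathrm{non}(\mathcal M)$ to construct MED families. Lemma 3 is modelled on [3, 12], and Lemma 4 is Bartoszyński's argument [2]. The main new step is Lemma 6. Theorem C needs only Lemma 3.

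For standard descriptive set theory, see [15].

## 2. Attaching witnesses

Throughout, $X$ is a zero-dimensional Polish space and $A\subseteq X$. Put
$$X^*=\omega\times X^{<\omega},\qquad A^*=\omega\times A^{<\omega},$$
and fix a topological embedding $\iota:X^*\to2^\omega$.

The space $X^*$ is the sum of $\aleph_0$ copies of each power $X^r$. The same is true of $(X^*)^3\times2\times\omega$, and of the space of all group words in the alphabet $X^*$. So each of these spaces can be identified with $X^*$ in such a way that the points built from $A$ correspond to $A^*$.

A subset of a Polish space $P$ is an *$A$-union* if it is a countable union of sets of the form
$$\{y\in P:\exists\bar a\in A^r\ (\bar a,y)\in R\},$$
where $r\ge0$ and $R\subseteq X^r\times P$ is $G_\delta$. Equivalently, it equals $\bigcup_{a\in A^*}R_a$ for a single $G_\delta$ set $R\subseteq X^*\times P$, where $R_a$ denotes the section at $a$.

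The $A$-unions include all $G_\delta$ and $F_\sigma$ sets. They are closed under countable unions and continuous preimages. They are also closed under images by topological embeddings of Polish spaces, because Polish subspaces are $G_\delta$.

**Definition.** The set $A$ is *certified* if $X\setminus A$ is an $A$-union. It is *rich* if there is a Borel map $\nu:X^*\to\omega^\omega$ such that $\nu[A^*]$ is nonmeager.

If $A$ is rich, then $|A^*|=|A|\ge\mathrm{non}(\mathcal M)$. If $A$ is certified, then
$$2^\omega\setminus\iota[A^*]\text{ is an $A$-union.}\tag{1}$$
Indeed, $2^\omega\setminus\iota[X^*]$ is $F_\sigma$, and $X^*\setminus A^*$ consists of the tuples with some coordinate in $X\setminus A$.

**Lemma 1.** If $A$ is certified and rich, then so is the graph $A'\subseteq X\times\omega^\omega$ of any function from $A$ to $\omega^\omega$.

*Proof.* The projection onto $X$ is continuous and maps $A'$ onto $A$. So $A'$ is rich, and every $A$-union is an $A'$-union. Since $A'$ is a function,
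$$(x,u)\notin A'\iff x\notin A\ \text{ or }\ \exists(a,w)\in A'\ (x=a\wedge u\ne w).$$
The right side defines an $A'$-union. ∎

**Lemma 2.** If $\kappa$ satisfies condition 5 of Theorem A, then there is a certified rich set of size $\kappa$.

*Proof.* Let $A\subseteq 2^\omega$ witness condition 5, and let $U\subseteq2^\omega\times2^\omega$ be a universal $G_\delta$ set. Choose $c:A\to2^\omega$ with $\bigcup_{a\in A}U_{c(a)}=2^\omega\setminus A$. Choose $d:A\to\omega^\omega$ with nonmeager range. Then
$$A'=\{(a,c(a),d(a)):a\in A\}$$
is rich. A triple $(x,u,v)$ lies outside $A'$ exactly when some $(a,u',v')\in A'$ satisfies
$$x\in U_{u'}\quad\text{or}\quad\bigl(x=a\wedge(u,v)\ne(u',v')\bigr).$$
So $A'$ is certified. ∎

## 3. Maximal families are certified and rich

In this section $\varphi$ denotes a function $[\omega]^{<\omega}\to\omega$ with $\varphi(F)\notin F$ for all $F$. We say that $\varphi$ *escapes* $g\in\omega^\omega$ if $\varphi(F)\notin g[F]$ for all but finitely many $F$.

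**Lemma 3.** For every $\varphi$ there is $f\in S_\infty$ with the following properties.

- (a) If $g\in S_\infty$ and $\varphi$ escapes both $g$ and $g^{-1}$, then $f\cap g$ is finite.
- (b) If $G$ is a cofinitary group and $\varphi$ escapes all its members, then $f\notin G$ and $\langle G,f\rangle$ is cofinitary.

*Proof.* We add one pair to $f$ at each stage $s$. Let $m_s$ be the least number not yet in the domain if $s$ is even, and the least number not yet in the range if $s$ is odd. Put
$$F_s=\{m_0,v_0,\dots,m_{s-1},v_{s-1},m_s\},\qquad v_s=\varphi(F_s).$$
Set $f(m_s)=v_s$ if $s$ is even, and $f(v_s)=m_s$ if $s$ is odd. Then $f$ is a permutation. The sets $F_s$ strictly increase, and (a) follows.

For (b), we have $f\notin G$ by (a). Every element of $\langle G,f\rangle$ is conjugate to an element of $G$ or to a product
$$g_kf^{\varepsilon_k}\cdots g_1f^{\varepsilon_1}\qquad(k\ge1,\ g_i\in G,\ \varepsilon_i=\pm1)$$
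in which $g_i=1$ implies $\varepsilon_{i+1}=\varepsilon_i$, with indices taken modulo $k$.

A fixed point of this product gives a closed path that traverses $k$ pairs of $f$. Let $s$ be the latest stage at which one of these pairs was added. It suffices to bound $s$ independently of the fixed point. So suppose $s$ is large enough that $v_s\notin g_i^{\pm1}[F_s]$ for all $i$, and that no $g_i\ne1$ fixes $v_s$.

Say the $i$th traversal uses the pair of stage $s$, and suppose first that it ends at $v_s$. The next traversal starts at $g_i(v_s)$, so $g_i(v_s)\in F_s\cup\{v_s\}$. By the choice of $s$, this forces $g_i(v_s)=v_s$, and hence $g_i=1$.

Only one pair of stage at most $s$ contains $v_s$. So the next traversal uses that same pair backwards, giving $\varepsilon_{i+1}=-\varepsilon_i$. This is a contradiction. If instead the $i$th traversal starts at $v_s$, apply the same argument to the preceding traversal. ∎

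**Lemma 4.** Let $N\subseteq\omega^\omega$ contain every function computable from finitely many of its members. If $N$ is meager, then some $\varphi$ escapes every member of $N$.

*Proof.* We first show that some function is e.d. from all members of $N$. Suppose not. We show that $N\cap2^\omega$ is nonmeager in $2^\omega$. This is a contradiction, since $\omega^\omega$ is computably homeomorphic to a cocountable subset of $2^\omega$.

Let $M_0\subseteq M_1\subseteq\cdots$ be closed nowhere dense subsets of $2^\omega$. Choose $n^+>n$ and $s_n:[n,n^+)\to2$ such that no member of $M_n$ extends $s_n$. Take $g\in N$ with $g(n)=n^+$ infinitely often.

Compute from $g$ a sequence $0=n_0<n_1<\cdots$ with $n_{i+1}\ge g(n)$ for all $n<n_i$. Infinitely many of the intervals $[n_i,n_{i+2})$ contain the domain of some $s_n$. Keeping only the even or only the odd $i$, we obtain disjoint intervals $Q_0<Q_1<\cdots$, computable from $g$, with the same property.

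Let $\theta(k)$ code a list of $k+1$ of the functions $s_n$ whose domains lie in distinct intervals $Q_i$ with $i\ge k$. Take $g'\in N$ agreeing with $\theta$ infinitely often.

At stage $k$, check whether $g'(k)$ codes $k+1$ nonempty finite binary functions whose domains lie in distinct intervals $Q_i$ with $i\ge k$. If it does, select the first one whose interval has not been used before. Let $x\in2^\omega$ be the union of the selected functions, extended by zeros. Only stages $k\le i$ affect $Q_i$, so $x\in N$. Since $x$ extends infinitely many $s_n$, it avoids $\bigcup_nM_n$, as required.

Now let $h$ be e.d. from all members of $N$. Using a computable bijection, regard $h$ as defined on the pairs $(F,m)$ with $m\in F\in[\omega]^{<\omega}$. Fix a computable coding in which each finite function has infinitely many codes. Let $\varphi(F)\notin F$ be a code for the function $m\mapsto h(F,m)$.

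Given $g\in N$, let $\tilde g(F,m)$ be the value at $m$ of the function coded by $g(m)$, or $0$ if this is undefined. Then $\tilde g\in N$. If $g(m)=\varphi(F)$ with $m\in F$, then $\tilde g(F,m)=h(F,m)$. This happens only finitely often, so $\varphi$ escapes $g$. ∎

**Lemma 5.** Every MED family is certified and rich in $X=\omega^\omega$. Every MEP family and every MCG is certified and rich in $X=S_\infty$.

*Proof.* If $A$ is an MED or MEP family, then for $f\in X$,
$$f\notin A\iff\exists g\in A\ (f\ne g\text{ and }f\cap g\text{ is infinite}).$$
If $A$ is an MCG, then $f\notin A$ exactly when there are a group word $W$ and a tuple $\bar g$ from $A$ such that $W(\bar g,f)\ne1$ and $W(\bar g,f)$ has infinitely many fixed points. The conditions on $(g,f)$ and on $(\bar g,f)$ are $G_\delta$. So $A$ is certified.

Let $\nu(j,\bar a)$ be the function computed by the $j$th program with oracle $\bar a$ if that function is total, and the zero function otherwise. Then $\nu$ is Borel.

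Suppose $N=\nu[A^*]$ is meager. By Lemma 4, some $\varphi$ escapes all members of $N$. In the MED case, $m\mapsto\varphi(\{m\})$ contradicts maximality. In the other two cases $N$ contains the members of $A$ and their inverses, so Lemma 3 contradicts maximality. Hence $A$ is rich. ∎

## 4. The catching lemma

One lemma will serve for both functions and groups. Its data are the following.

- Nonempty finite sets $K_i$. Put $Y=\prod_iK_i$ and $Y_n=\prod_{i<n}K_i$. For $u\in Y_n$, let $[u]=\{z\in Y:u\subseteq z\}$.
- A countable set $E=\bigsqcup_nE_n$, with each $E_n$ nonempty. Every $e\in E_n$ has *level* $\ell(e)=n$, a *reach* $\rho(e)\ge n$, and a *label* $\lambda(e)\in Y_n$.
- A Borel map $z\mapsto C_z$ from $Y$ to $\mathcal P(E)$, such that $\lambda(e)\subseteq z$ for all $e\in C_z$.

**Lemma 6.** Let $A$ be rich. Let $Z=\zeta[A^*]$ for a Borel map $\zeta:X^*\to Y$, and suppose that $Y\setminus Z$ is an $A$-union. Then there are pairwise disjoint finite intervals $J_t\subseteq\omega$ $(t\in\omega^{<\omega})$, of unbounded lengths, and a Borel map $a\mapsto p_a$ from $X^*$ to $\mathcal P(E)$, such that:

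- (a) For each $a$, the intervals $[\ell(e),\rho(e)]$ with $e\in p_a$ are pairwise disjoint. Each $J_t$ contains at most two of their endpoints.
- (b) If $a\ne a'$, then $\ell[p_a]\cap\ell[p_{a'}]$ is finite.
- (c) If $a\in A^*$ and $z\in Z$, then $p_a\cap C_z$ is finite.
- (d) For every $s\in\prod_nE_n$, either there is $a\in A^*$ with $s(n)\in p_a$ for infinitely many $n$, or there is $z\in Z$ with
$$\sup_t\bigl|\{n\in J_t:s(n)\in C_z\}\bigr|=\infty.$$

Here is the idea. We guess values of $s$, and secure (c) using a $G_\delta$ set that contains a limit of their labels. But (b) forces different $G_\delta$ sets to use different positions, and changing the positions might change the limit. We avoid this circle by guessing whole blocks of values with nearly equal labels. The limit is then fixed before we choose positions inside the blocks.

*Proof.* **Blocks.** For $t\in\omega^k$, the interval $J_t$ will have $2^k|Y_k|$ elements, all at least $k$. A *$t$-block* consists of some $u\in Y_k$ and a family $(e_\beta)_{\beta\in\{0,1\}^k}$ in $E$ such that:

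- the $e_\beta$ have distinct levels, all in $J_t$;
- $u\subseteq\lambda(e_\beta)$ for all $\beta$.

By the pigeonhole principle, for every $s\in\prod_nE_n$ there is a $t$-block all of whose $e_\beta$ are values of $s$. There are countably many $t$-blocks. List them, allowing repetitions, as $B_{t^\frown j}$ for $j\in\omega$.

Choose the intervals and these lists recursively, along an enumeration of $\omega^{<\omega}$ in which each sequence follows its proper initial segments. Make the intervals pairwise disjoint, and for $t\ne\emptyset$ require
$$\rho(e)<\min J_t\quad\text{for all $e$ occurring in }B_t.\tag{2}$$

**Parameters.** Let $\nu$ witness that $A$ is rich. Write
$$Y\setminus Z=\bigcup_{b\in A^*}\bigcap_j(R_j)_b,$$
where $R_0\supseteq R_1\supseteq\cdots$ are open in $X^*\times Y$. As in §2, read each $a\in X^*$ as a tuple
$$(a_0,a_1,a_2,\varepsilon,i)\in(X^*)^3\times2\times\omega.$$
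Put $x_a=\nu(a_0)$ and $h_a=\nu(a_1)$, and define
$$
\begin{array}{lll}
O^a_j=(R_j)_{a_2},&D_a=\emptyset&\text{if }\varepsilon=0,\\[2pt]
O^a_j=[\zeta(a_2){\restriction}j],&D_a=C_{\zeta(a_2)}&\text{if }\varepsilon=1.
\end{array}
$$
The coordinate $i$ serves only to provide infinitely many parameters with the same data.

Write $B_{x_a\restriction(k+1)}=(u_k^a,(e^a_{k,\beta})_\beta)$. From this block select the element indexed by the code of $a$:
$$e_k^a=e^a_{k,\,\iota(a)\restriction k}.$$
Finally, put
$$p_a=\bigl\{e_k^a:\exists j\ \bigl(h_a(j)=k\ \wedge\ [u_k^a]\subseteq O_j^a\bigr)\bigr\}\setminus D_a.$$
The condition $[u]\subseteq(R_j)_b$ is open in $b$, since $[u]$ is compact. So $a\mapsto p_a$ is Borel.

**Proof of (a).** By (2),
$$\ell(e_k^a)\le\rho(e_k^a)<\min J_{x_a\restriction(k+1)}\le\ell(e_{k+1}^a).$$
This gives disjointness. The interval $J_t$ contains $\ell(e_k^a)$ only when $t=x_a{\restriction}k$, so it contains at most one of the levels.

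Suppose $J_t$ contains both $\rho(e_k^a)$ and $\rho(e_{k'}^a)$, where $k<k'$. Then it contains $\ell(e_{k+1}^a)$, so $t=x_a{\restriction}(k+1)$. This contradicts the displayed inequality. So $J_t$ also contains at most one of the reaches.

**Proof of (b).** If $x_a\ne x_{a'}$, the two parameters use only finitely many common intervals $J_t$. If $x_a=x_{a'}$, they use the same blocks. They select elements of different levels as soon as $\iota(a){\restriction}k\ne\iota(a'){\restriction}k$.

**Proof of (c).** Suppose $p_a\cap C_z$ is infinite. Whenever $e_k^a$ lies in this intersection, we have $z\in[u_k^a]\subseteq O_j^a$ for some $j$ with $h_a(j)=k$. Distinct $k$ require distinct $j$, and the sets $O_j^a$ decrease. Hence $z\in\bigcap_jO_j^a$.

If $\varepsilon=0$, this contradicts $z\in Z$. If $\varepsilon=1$, then $z=\zeta(a_2)$, so $C_z=D_a$ is disjoint from $p_a$. This is again a contradiction.

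**Proof of (d).** Fix $s$. For each $t$, choose $\psi(t)$ so that the elements of $B_{t^\frown\psi(t)}$ are values of $s$. Comeagerly many $x\in\omega^\omega$ satisfy $x(k)=\psi(x{\restriction}k)$ for infinitely many $k$. Choose such an $x=\nu(a_0)$ with $a_0\in A^*$.

Let $u_k$ be the first component of $B_{x\restriction(k+1)}$. By compactness, there are $z\in Y$ and an infinite set
$$L\subseteq\{k:x(k)=\psi(x{\restriction}k)\}$$
such that every neighbourhood of $z$ contains $[u_k]$ for all but finitely many $k\in L$.

If $z\notin Z$, take $\varepsilon=0$ and choose $a_2\in A^*$ with $z\in\bigcap_j(R_j)_{a_2}$. If $z\in Z$, take $\varepsilon=1$ and choose $a_2\in A^*$ with $\zeta(a_2)=z$. This determines a set $D$ and open neighbourhoods $O_j$ of $z$.

Choose $k_0<k_1<\cdots$ in $L$ with $[u_{k_j}]\subseteq O_j$. By richness again, there is $a_1\in A^*$ such that
$$L'=\{k_j:\nu(a_1)(j)=k_j\}$$
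is infinite.

Put $a(i)=(a_0,a_1,a_2,\varepsilon,i)\in A^*$. For every $i$ and every $k\in L'$, the element $e_k^{a(i)}$ is a value of $s$ and lies in $p_{a(i)}\cup D$.

Suppose the first alternative in (d) fails. Then for each $i$ we have $e_k^{a(i)}\in D$ for all but finitely many $k\in L'$. In particular $D\ne\emptyset$, so $z\in Z$ and $D=C_z$.

Given $r$, take $k\in L'$ so large that the strings $\iota(a(i)){\restriction}k$ for $i<r$ are distinct, and that $e_k^{a(i)}\in C_z$ for all $i<r$. These are $r$ values of $s$ in $C_z$ with distinct levels in $J_{x\restriction k}$. So the second alternative holds. ∎

## 5. Constructing the maximal families

**Proposition 7.** Let $A$ be certified and rich. Then there are an MED family and a free group that is an MEP family, both of size $|A|$. If $A$ belongs to one of the classes $\mathbf\Pi^1_1,\mathbf\Pi^1_2,\dots$, then both families can be taken in that class.

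The proof occupies the rest of this section.

### 5.1. Functions

Take $Y=2^\omega$, $E_n=\{n\}\times\omega$ and $\rho=\ell$. Fix an injection $\#:2^{<\omega}\to\omega$. Give $(n,v)$ the label $u$ if $v=\#u$ and $|u|=n$, and the label $0^n$ otherwise. Let $C_z$ be the function $n\mapsto\#(z{\restriction}n)$. These functions are pairwise e.d.

By (1), Lemma 6 applies with $\zeta=\iota$. By (a), each $p_a$ is a partial function. For $a\in X^*$, let $f_a$ equal $p_a$ on its domain and $C_{\iota(a)}$ elsewhere.

For distinct $a,a'\in A^*$, the set
$$f_a\cap f_{a'}\subseteq(p_a\cup C_{\iota(a)})\cap(p_{a'}\cup C_{\iota(a')})$$
is finite by (b) and (c).

By (a), $f_a$ differs from $C_{\iota(a)}$ at no more than two places in each $J_t$. Given $f\in\omega^\omega$, apply (d) to $s(n)=(n,f(n))$. Either alternative gives $a\in A^*$ with $f\cap f_a$ infinite. So $\{f_a:a\in A^*\}$ is an MED family.

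The Borel map $a\mapsto f_a$ is injective on all of $X^*$. Indeed, the lengths of the $J_t$ are unbounded, so $f_a=f_{a'}$ implies that $C_{\iota(a)}\cap C_{\iota(a')}$ is infinite. In particular, the family has size $|A|$.

### 5.2. Groups

**The initial action.** Free groups are residually finite. So for each $i$ there are a finite group $K_i$ with $|K_i|\ge2$ and a homomorphism $q_i$ from the free group on $\{0,1\}^i$ to $K_i$ that kills no nonempty reduced word of length at most $i$. Define
$$\pi:2^\omega\to Y=\prod_iK_i,\qquad\pi(z)=(q_i(z{\restriction}i))_i.$$
This map is continuous. A nonempty reduced word over $2^\omega$ has nontrivial image in $K_i$ for all large $i$. Thus $\pi$ is injective, and its range freely generates a subgroup $\Lambda\le Y$.

Put $\gamma_a=\pi(\iota(a))$ for $a\in X^*$, and let
$$Z=\langle\gamma_a:a\in A^*\rangle.$$
Identifying the space of words with $X^*$ as in §2, we have $Z=\zeta[A^*]$ for a Borel map $\zeta$.

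We check that $Y\setminus Z$ is an $A$-union. The group $\Lambda$ is $\sigma$-compact, so $Y\setminus\Lambda$ is $G_\delta$.

The reduced words over $2^\omega$ of a fixed length $r$ and a fixed sign pattern form an open subset of $(2^\omega)^r$. This is a countable union of compact sets $Q$. On each $Q$, evaluation in $Y$ is continuous and injective, hence an embedding. A reduced word evaluates outside $Z$ exactly when one of its letters lies outside $\iota[A^*]$. By (1) and the closure properties in §2, $\Lambda\setminus Z$ is an $A$-union.

We construct permutations of the countable set $\Omega=\bigsqcup_nY_n$, and call $Y_n$ its $n$th level. Each $\gamma\in Y$ acts on $Y_n$ by left multiplication by $\gamma{\restriction}n$. If $\gamma\ne1$, it has no fixed points on sufficiently high levels.

Let $C_\gamma$ be the graph of this permutation of $\Omega$, and put
$$E_n=Y_n\times\bigcup_{n'\ge n}Y_{n'}.$$
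For $e=(m,v)\in E_n$, let $\rho(e)$ be the level of $v$. Let $\lambda(e)=vm^{-1}$ if $v\in Y_n$, and let $\lambda(e)$ be the identity of $Y_n$ otherwise. These data satisfy the hypotheses of Lemma 6. Take $J_t$ and $p_a$ from that lemma.

**Surgery.** For $a\in X^*$, let $\tau_a$ exchange $\gamma_am$ and $v$ for every $(m,v)\in p_a$, and fix all other points. By (a), these exchanges involve disjoint sets, so $\tau_a$ is a permutation with $\tau_a^2=1$. Put
$$g_a=\tau_a\gamma_a,\qquad G=\langle g_a:a\in A^*\rangle.$$
Then $p_a\subseteq g_a$.

For a word $W$ over $X^*$, write $W(g)$ and $W(\gamma)$ for its evaluations at the $g_a$ and at the $\gamma_a$. Each $\gamma_a$ preserves every level. The permutation $\tau_a$ is the identity on $Y_n$ unless $n$ is the level or the reach of a member of $p_a$. Hence (a) gives:

> (3) If $W$ has length $r$, then for each $t$ the permutations $W(g)$ and $W(\gamma)$ coincide on $Y_n$ for all but at most $2r$ numbers $n\in J_t$.

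If $W(g)=W'(g)$, then by (3) the permutations $W(\gamma)$ and $W'(\gamma)$ coincide on infinitely many levels, so they are equal. Thus $W\mapsto W(g)$ is a Borel injection on the Polish space of all reduced words over $X^*$. In particular, $G$ is free and has size $|A|$.

**Claim 1.** *$G$ is cofinitary.*

*Proof.* It suffices to show that $W(g)$ has finitely many fixed points when $W$ is a nonempty cyclically reduced word over $A^*$. Let $\mathcal U$ be the finite set of nonempty consecutive subwords of cyclic shifts of $W$. All of them are reduced. By freeness, (b) and (c), we can choose $n_0$ such that:

- (i) for $U\in\mathcal U$, the permutation $U(\gamma)$ has no fixed point on any level $\ge n_0$;
- (ii) for distinct $a,a'$ occurring in $W$, the set $\ell[p_a]\cap\ell[p_{a'}]$ lies below $n_0$;
- (iii) for $a$ occurring in $W$ and $U\in\mathcal U$, no member of $p_a$ of level $\ge n_0$ lies in the graph of $U(\gamma)^{\pm1}\gamma_a$.

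Expand $W(g)$ using $g_a=\tau_a\gamma_a$ and $g_a^{-1}=\gamma_a^{-1}\tau_a$. A fixed point of $W(g)$ gives a closed path, each step of which applies one of these factors. The factors are permutations and the levels are finite, so only finitely many of these paths visit a level below $n_0$. We show that there are no others.

Suppose the lowest level visited by such a path is $n\ge n_0$. Call a step a *jump* if it applies some $\tau_a$ and moves the current point. By (i) with $U=W$, the path has a jump. Levels change only at jumps.

A jump arising from $e\in p_a$ visits both levels $\ell(e)$ and $\rho(e)$. If either of them is $n$, then $\ell(e)=n$, by the minimality of $n$. By (ii) and (a), all jumps that touch level $n$ therefore arise from the same $a$ and the same pair $(m,v)\in p_a$.

Take a jump ending at a point $b$ of level $n$. The next jump in cyclic order, possibly the same one, starts at a point $b'$ of level $n$. Then
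$$b,b'\in\{\gamma_am,v\},\qquad b'=U(\gamma)b,$$
where $U$ is the word formed by the intervening $\gamma$-steps.

If $U$ were empty, two $\tau_a$-steps would be adjacent. This happens only inside $g_a^{-1}g_a$, which is excluded because $W$ is cyclically reduced. So $U\in\mathcal U$.

By (i), $b\ne b'$. Thus $\{b,b'\}=\{\gamma_am,v\}$, and $v=U(\gamma)^{\pm1}\gamma_am$. This contradicts (iii). ∎

**Claim 2.** *Every permutation $f$ of $\Omega$ has infinite intersection with some member of $G$.*

*Proof.* Since $|K_i|\ge2$ for all $i$, we have $|Y_n|>\sum_{j<n}|Y_j|$. So we can choose $s(n)\in f\cap E_n$ for every $n$. Apply (d).

In the first alternative, $f\cap g_a\supseteq f\cap p_a$ is infinite for some $a\in A^*$.

In the second, there is a word $W$ over $A^*$ such that the number of levels in $J_t$ on which $f$ meets $W(\gamma)$ is unbounded as $t$ varies. By (3), the same holds for $W(g)$. So $f\cap W(g)$ is infinite. ∎

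After identifying $\Omega$ with $\omega$, the two claims say that $G$ is an MEP family.

### 5.3. Complexity

Suppose $A$ is $\mathbf\Pi^1_k$, where $k\ge1$. Then so are $A^*$ and the set of reduced words over $A^*$. Our families are the images of these two sets under Borel injections defined on the whole ambient Polish spaces.

By the Lusin–Souslin theorem, such an injection has Borel range and Borel inverse. So, as in [4], the images are $\mathbf\Pi^1_k$. This completes the proof of Proposition 7. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Let $A$ be a family as in condition 1, 2 or 3. By Lemma 5, it is certified and rich. So $\kappa\ge\mathrm{non}(\mathcal M)$, and by equation (1) the set $\iota[A^*]$ witnesses condition 5.

Condition 5 implies conditions 1 and 4, by Lemma 2 and Proposition 7. Condition 4 implies conditions 2 and 3. ∎

**Proof of the Corollary.** For part 1, we use Hausdorff's ZFC theorem [9] that $2^\omega$ is the union of a strictly increasing sequence $(H_\alpha)_{\alpha<\omega_1}$ of $G_\delta$ sets. Choose $z_\alpha\in H_{\alpha+1}\setminus H_\alpha$, and let $A=\{z_\alpha:\alpha<\omega_1\}$.

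Each $H_\alpha\cap A$ is countable, so each $H_\alpha\setminus A$ is $G_\delta$. These sets cover the complement of $A$. Hence $\aleph_1$ satisfies condition 5 when $\mathrm{non}(\mathcal M)=\aleph_1$. The second assertion follows from $\mathrm{non}(\mathcal M)\le\mathfrak a_g\le2^{\aleph_0}$.

For part 2, let $A\subseteq\mathcal P(\omega)$ be a maximal independent family of size $\mathfrak i$. Then $x\notin A$ exactly when there are disjoint finite sets $F_0,F_1\subseteq A$ such that $x\notin F_0\cup F_1$ and $x$ does not split $\bigcap F_0\setminus\bigcup F_1$.

For fixed $F_0,F_1$, this condition on $x$ is $F_\sigma$. So the complement of $A$ is a union of at most $\mathfrak i$ closed sets. Balcar, Hernández-Hernández and Hrušák [1] proved that $\mathrm{cof}(\mathcal M)\le\mathfrak i$, so $\mathrm{non}(\mathcal M)\le\mathfrak i$. Thus $\mathfrak i$ satisfies condition 5. ∎

**Proof of Theorem B.** Let $A$ be the given family. By Functional Projection, it is the domain of a function into $\omega^\omega$ whose graph $A'$ is $\mathbf\Pi^1_n$. We have $|A'|=\kappa$, and $A'$ is certified and rich by Lemmas 5 and 1. Apply Proposition 7 to $A'$. ∎

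**Proof of Theorem C.** Let $G$ be an MCG, and suppose it is not oligomorphic. Take the least $k\geq0$ such that $G$ has infinitely many orbits on $\omega^{k+1}$. It has finitely many orbits on $\omega^k$, so the stabilizer $H$ of some $k$-tuple has infinitely many orbits on $\omega$.

The subgroup $H$ has countable index. Write $G=\bigcup_{i\in\omega}Hg_i$. For nonempty finite $F\subseteq\omega$, the set
$$\bigcup_{i\le\max F}Hg_i[F]$$
is a finite union of $H$-orbits, so its complement is infinite. Choose $\varphi(F)$ outside this set and outside $F$, and put $\varphi(\emptyset)=0$.

If $g\in Hg_i$, then $\varphi(F)\notin g[F]$ whenever $\max F\ge i$. So $\varphi$ escapes every member of $G$. By Lemma 3(b), $G$ is not maximal. This contradiction shows that $G$ is oligomorphic.

A $G_\delta$ subgroup of a Polish group is closed. So it remains to check the well-known fact that a closed oligomorphic group $G$ is not cofinitary.

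Such a group is the automorphism group of the structure $M$ on $\omega$ whose relations are the $G$-orbits on tuples. By the Ryll-Nardzewski theorem, $M$ is $\aleph_0$-categorical.

An elementary extension of $M$ of size greater than $2^{\aleph_0}$ contains distinct elements $b,b'$ with the same type over $M$. Hence some further elementary extension $M'$ has an automorphism $\alpha$ that fixes $M$ pointwise and sends $b$ to $b'$.

Take a countable elementary substructure of $(M',\alpha)$ containing $M\cup\{b\}$. Its reduct to the original language is isomorphic to $M$, and $\alpha$ restricts to a non-identity automorphism of it with infinitely many fixed points. So $G$ contains such a permutation, and is not cofinitary. ∎
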